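\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sT}{\mathscr T}
\newcommand{\sS}{\mathscr S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\ul}{\underline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Gromov's theorems in topological symplectic geometry]{Gromov's theorems in topological symplectic geometry: exact $C^0$-Lagrangians and non-squeezing}
\author{Claude}
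\date{Autonomous unpublished manuscript}

\begin{abstract}
Symplectic homeomorphisms and $C^0$-Lagrangian submanifolds are defined by local approximations, which need not agree on overlaps. The rigidity theorems of smooth symplectic geometry therefore do not pass to them by a limit argument.

We prove that two theorems of Gromov hold nevertheless. A closed $C^0$-Lagrangian in $\R^{2n}$ has a non-zero Liouville class, so it is never simply connected. A topological symplectic embedding cannot squeeze a ball into a thinner cylinder.

The proof starts from Fukaya's idea of taking inductive limits of filtered objects along Cauchy sequences for the Hofer distance. We take such limits in each chart, glue them at small energy, and then raise the energy by obstruction theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ and $X'$ be symplectic manifolds of dimension $2n$. By the theorem of Eliashberg and Gromov, a diffeomorphism that is a uniform limit of symplectomorphisms is symplectic. This motivates the next definition, in which we follow Buhovsky--Opshtein \cite{BO} and Humili\`ere--Leclercq--Seyfaddini \cite{HLS}.

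\begin{defn}
\begin{enumerate}
\item A homeomorphism $f$ from an open set $U\subset X$ onto an open subset of $X'$ is a \emph{symplectic homeomorphism} if every point of $U$ has a neighborhood on which $f$ is a uniform limit of smooth symplectic embeddings. We also call $f:U\to X'$ a \emph{topological symplectic embedding}.
\item A subset $L\subset X$ is a \emph{$C^0$-Lagrangian} if every point of $L$ has a neighborhood $U$ and a topological symplectic embedding $f:U\to T^*\R^n$ with $f(L\cap U)=\R^n\cap f(U)$.
\end{enumerate}
\end{defn}

The definition has to be local for these maps to form a pseudogroup, that of topological symplectic manifolds. But the approximations near different points are then unrelated. We do not know whether $f$ can be approximated on all of $U$, or whether a $C^0$-Lagrangian can be approximated by smooth embedded ones.

Gromov \cite{Gr} proved that $\R^{2n}$ contains no closed exact Lagrangian submanifold, and that a ball cannot be squeezed into a thinner cylinder. The problem we settle is whether these theorems hold in the topological category. To our knowledge neither was known there, and a $C^0$-Lagrangian sphere $S^3\subset\R^6$, for example, had not been excluded.

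For a compact set $K\subset X$, let $e(K)$ be its displacement energy. It is the infimum of $\int_0^1(\max H_s-\min H_s)\,ds$ over the compactly supported Hamiltonians whose time-one map $\varphi_H$ displaces $K$, and it is $\infty$ if there is none.

\begin{thm}\label{thm:lag}
Let $N$ be a smooth manifold. Every closed connected $C^0$-Lagrangian $L\subset T^*N$ carries a class $\lambda_L\in H^1(L;\R)$, equal to the Liouville class when $L$ is smooth, and the following hold.
\begin{enumerate}
\item $e(L)>0$.
\item If $\lambda_L=0$, then $e(L)=\infty$.
\end{enumerate}
\end{thm}

The class $\lambda_L$ is defined in Definition \ref{def:liou}. Since compact subsets of $\R^{2n}$ are displaceable, we obtain:

\begin{cor}\label{cor:lag}
A closed connected $C^0$-Lagrangian $L\subset\R^{2n}$ has $\lambda_L\ne0$, and hence $H^1(L;\R)\neq0$. In particular, $\R^{2n}$ contains no $C^0$-Lagrangian sphere for $n\ge2$.
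\end{cor}

Let $B^{2n}(r)$ be the open ball of radius $r$.

\begin{thm}\label{thm:squeeze}
If there is a topological symplectic embedding of $B^{2n}(r)$ into $B^2(R)\times\R^{2n-2}$, then $r\le R$.
\end{thm}

For every $n\ge2$ there is a symplectic form on $\R^{2n}$ with a closed exact Lagrangian submanifold \cite{Gr,BP}. These forms remain exotic in the topological category.

\begin{cor}\label{cor:exotic}
If $(\R^{2n},d\theta)$ contains a closed exact Lagrangian submanifold, then it has no topological symplectic embedding into the standard $\R^{2n}$.
\end{cor}

These results are proved in Section \ref{sec:proof}.

\begin{rem}
One cannot define $\lambda_L$ by integration. Every Jordan curve of measure zero in $\R^2$ is a $C^0$-Lagrangian, and along a spiral the primitive of the Liouville form can be unbounded. In dimension at least six, symplectic homeomorphisms can even change the area of smooth symplectic discs \cite{BO}.
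\end{rem}

Our starting point is the idea of \cite{Fu}. There, objects of a filtered category are compared by morphisms with energy loss, a Cauchy sequence for the resulting Hofer distance has an inductive limit, and the limit is controlled through almost isomorphisms. We apply this to the local approximations of a symplectic homeomorphism. Our filtered categories are Tamarkin's categories of sheaves, because they can be restricted to arbitrary open sets.

The limits define an object near each point of $L$, unique up to shifts of degree and energy. The monodromy of the energy shift is $\lambda_L$. The local objects cannot simply be glued, since Tamarkin's categories do not form a sheaf. We show that they can be glued below a small energy $\delta$, and that $\delta$ can be increased indefinitely when $\lambda_L=0$.

We now describe earlier work. The sheaf-theoretic form of the limit construction is due to Asano--Ike \cite{AI2} and Guillermou--Viterbo \cite{GV}, who quantize limits of globally defined Hamiltonian diffeomorphisms. See \cite{AIKL} for the contact case and \cite{CT} for a Birkhoff theorem for certain $C^0$ Lagrangians. A smooth $C^0$-Lagrangian is Lagrangian by \cite{HLS}. Membrez--Opshtein \cite{MO} proved the invariance of the area homomorphism for homeomorphisms between two smooth Lagrangians. Joksimovi\'c \cite{Jo} obtained cohomological restrictions on topological symplectic manifolds under a Lipschitz hypothesis. For smooth $L$, Theorem \ref{thm:lag} (1) is due to Chekanov \cite{Ch}.

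Several ingredients of the proof have precedents. Sheaf-theoretic proofs of smooth non-squeezing are in \cite{Chi,Gu}. The exchange of two factors in Section \ref{sec:quant} is modeled on a trick of Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}. Locality at small energy underlies \cite{Ta2}, and Proposition \ref{prop:hom} is an analogue of Ike's formula \cite{Ik} for $\mu hom$. Doubling a Lagrangian and then separating the two copies is Guillermou's method \cite{Gu}; see also \cite{NS}. That method uses the geometry of a Legendrian lift, which we do not have. We replace it by an argument with ghost morphisms in the style of \cite{Chr}.

The paper is organized as follows. Section \ref{sec:review} lists the results we quote, and Section \ref{sec:bump} contains some computations. Section \ref{sec:quant} constructs the local limits, and Section \ref{sec:glue} glues local objects at small energy. Section \ref{sec:unique} proves local uniqueness and defines $\lambda_L$. Section \ref{sec:grow} raises the energy, and Section \ref{sec:proof} completes the proofs.

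\section{Hofer distance in Tamarkin categories: Review.}\label{sec:review}

The coefficient field is $k=\mathbb F_2$. Categories are stable $\infty$-categories and $\Hom$ denotes the morphism complex. Equalities between morphisms hold in the homotopy category.

Let $X=T^*N$. The Tamarkin category $\sT(X)$ is the quotient of the category of sheaves on $N\times\R_t$ by the sheaves whose microsupport has non-positive $dt$-component. The category $\sT$ of a point is symmetric monoidal with unit $\mathbf 1=k_{[0,\infty)}$, and $\sT(X)$ is the category of $\sT$-valued sheaves on $N$. For $F\in\sT(X)$, the part of the microsupport with $dt$-component $1$ lies in $X\times\R$. We write $\ms F\subset X$ for the closure of its projection. Functors between Tamarkin categories are always $\sT$-linear and preserve colimits.

Translation in $t$ defines functors $T_c$ and, for $c\ge0$, natural morphisms $\tau_c:F\to T_cF$. A \emph{shift} of $F$ is an object $T_cF[d]$ with $(d,c)\in\Z\times\R$. Put $I_\delta=k_{[0,\delta)}$. There is a fiber sequence
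\begin{equation}\label{eq:I}
F\otimes I_\delta\xrightarrow{\ \pi\ }F\xrightarrow{\ \tau_\delta\ }T_\delta F .
\end{equation}
Thus $F\otimes I_\delta\cong F\oplus T_\delta F[-1]$ whenever $\tau_\delta(F)=0$.

\begin{defn}
We call $F$ an \emph{$\eta$-retract} of $F'$ if there are morphisms with energy loss $\eta$, that is, $u:F\to T_\eta F'$ and $v:F'\to T_\eta F$, such that $vu=\tau_{2\eta}$. If also $uv=\tau_{2\eta}$, the objects are \emph{$\eta$-equivalent}. The \emph{Hofer distance} is the infimum of the $\eta$ for which they are $\eta$-equivalent.
\end{defn}

Up to normalization, this is the distance of \cite[Section 2]{Fu} and the interleaving distance of \cite{AI2}. We use the following known facts.

\begin{enumerate}
\item[(T1)] (\cite{Ta1,KSZ,Zh}.) For $W\subset X$ open, let $\sT(W)$ be the left orthogonal of the objects $F$ with $\ms F\cap W=\emptyset$. Its inclusion into $\sT(X)$ has a right adjoint $P_W$, which is $\sT$-linear, preserves colimits, and identifies $\sT(W)$ with the quotient by those objects. If $F\in\sT(W)$, then $\ms F\subset\overline W$. If $\ms F$ is a compact subset of $W$, then $F\in\sT(W)$. If $W$ lies over a coordinate chart of $N$, then $\sT(W)$ can be computed in that chart.

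\item[(T2)] (\cite{KSZ,Zh}.) We have $\sT(W_1)\otimes_\sT\sT(W_2)=\sT(W_1\times W_2)$, with projector $P_{W_1}\otimes P_{W_2}$. Endofunctors of $\sT(X)$ are the same as \emph{kernels}, that is, objects of $\sT(X\times X^-)$, and $P_{W_2\times W_1}K=P_{W_2}KP_{W_1}$.

\item[(T3)] (\cite{GKS,Kuo,KSZ}.) A time-dependent Hamiltonian $H$ that is constant outside a compact set defines an equivalence $K_H$ with $\ms K_HF=\varphi_H(\ms F)$. On $X\times\R$ it moves microsupports by a lift of $\varphi_H$ that preserves the contact form. Composition of flows corresponds to composition of the $K_H$. For $H\le H'$ there are continuation morphisms $K_H\to K_{H'}$, compatible with each other and with composition. Constant Hamiltonians give $T_c$ and $\tau_c$.

Let $H\ge0$. Then $F\to K_HF$ is an isomorphism if $\ms F\cap\supp H=\emptyset$. Its fiber lies in $\sT(W)$ if $H$ has compact support in $W$.

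\item[(T4)] (\cite{AI1,AI2}.) Let $E\in\sT(T^*(N\times S^1))$, and suppose that the covector $\sigma$ dual to $s\in S^1$ satisfies $|\sigma|\le\epsilon$ on $\ms E$. Then the restrictions $E_s$ and $E_{s'}$ are $2\epsilon|s-s'|$-retracts of each other. Also, an object over a ball with $\ms$ in the zero section is pulled back from $\sT$.

\item[(T5)] (\cite{Ta1}.) Let $V=T^*\R^n$. Pass to the variables $(x+x')/2$ and $x-x'$, and take the Fourier transform in the second. This identifies kernels on $V$ with objects of $\sT(T^*V)$, their \emph{symbols}. The symbol of $\id$ is $k_{\{t\ge0\}}$. Microsupports are moved by a linear symplectomorphism that takes the diagonal to the zero section.

\item[(T6)] (\cite{KZ}.) The functor $A\mapsto(c\mapsto\Hom(\mathbf 1,T_cA))$ embeds $\sT$ into the derived category of persistence modules, and it has a left adjoint.

\item[(T7)] (\cite[Corollary 4.5]{AI2}, \cite[Propositions 6.22 and B.8]{GV}.) The Hofer distance on $\sT(X)$ is complete. An object at distance zero from a constructible object is isomorphic to it.
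\end{enumerate}

The limit in (T7) is the inductive limit along morphisms with summable energy losses, as in \cite[Section 4]{Fu}. It follows from (T1) that $\sT(W)$ is generated under colimits by the $\sT(W')$ with $W'\Subset W$, and that $P_{W\cup W'}=P_W\oplus P_{W'}$ for disjoint $W,W'$.

For two objects $F,F'$ put $M(c)=\Hom(F,T_cF')$ and $M(c-)=\colim_{\eta\downarrow0}M(c-\eta)$. The cone of $M(c-)\to M(c)$ is the \emph{jump} of $M$ at $c$.

\begin{lem}\label{lem:cont}
\begin{enumerate}
\item A map between two such modules is an isomorphism if its kernel and cokernel on cohomology are killed by every $\tau_\eta$, $\eta>0$. In particular, an object on which every such $\tau_\eta$ vanishes is zero.
\item If $M$ has no non-zero jump in $(a,b)$, then $M$ is constant on $[a,b)$.
\item If $\ms F$ is compact and $c>e(\ms F)$, then $\tau_c(F)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $F=\colim_{\eta\downarrow0}T_{-\eta}F$, we have $M(c)=\lim_{\eta\downarrow0}M(c+\eta)$. The same holds for the cone of the map in (1). On the cohomology of that cone all transition maps vanish, so the cone is zero.

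Given this continuity, (2) is the constant functor criterion \cite{RS}.

For (3), choose $H$ displacing $\ms F$ with energy less than $c$. By (T3), $\tau_c(F)$ factors through a shift of $K_HF$. By (T1), there is no non-zero morphism from $F$ to such a shift.
\end{proof}

\section{Bumps and bars.}\label{sec:bump}

Let $Y$ be a Euclidean space of dimension $m$, and put $\cO=k_{\{t\ge0\}}\in\sT(T^*Y)$. A \emph{bump} is a smooth function $h\ge0$ on $Y$ that is positive exactly on an open ball, is radial about its center, and has no other critical point in that ball. Its \emph{height} is $\delta=\max h$. We put
$$
G_h=k_{\{0\le t<h(y)\}}=\operatorname{fib}\big(\cO\to k_{\{t\ge h\}}\big).
$$
The set $\ms G_h$ lies over $\supp h$, in the union of the zero section and the graph of $-dh$. For $m=0$ we have $G_h=I_\delta$.

\begin{lem}\label{lem:end}
The complex $\Hom(G_h,T_cG_h)$ is $k\cdot\tau_c\cong k$ for $0\le c<\delta$. It is $k[-m-1]$ for $-\delta\le c<0$, and zero otherwise.
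\end{lem}

\begin{proof}
For continuous functions $a,b$ we have $\Hom(k_{\{t\ge a\}},k_{\{t\ge b\}})=\Gamma_{\{a\le b\}}(Y;k)$. Hence $\Hom(G_h,T_c\cO)$ is $\Gamma(\{h>c\};k)$ for $c\ge0$ and zero for $c<0$. Likewise $\Hom(G_h,k_{\{t\ge h+c\}})$ is zero for $c\ge0$ and $\Gamma_{\{h\ge-c\}}(Y;k)$ for $c<0$. The complex we want is the fiber of the map from the first to the second.
\end{proof}

\begin{lem}\label{lem:stalk}
Let $x$ be a point of the zero section. For $A,A'\in\sT$ there is a natural fiber sequence
\begin{equation}\label{eq:stalk}
\colim_{\delta\downarrow0}\Hom(T_\delta A,A')\to\Hom(A,A')\to\colim_{W\ni x}\Hom\big(P_W(\cO\otimes A),\cO\otimes A'\big).
\end{equation}
If $A=\mathbf 1\otimes A_0$ for a complex of vector spaces $A_0$ and $A'=T_cA$, the last term is $\operatorname{End}(A_0)$ for $c=0$ and zero for $c\ne0$.
\end{lem}

\begin{proof}
Call $h$ \emph{adapted} to $x$ if $dh(x)\ne0$. Then $x\notin\ms k_{\{t\ge h\}}$, so
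\begin{equation}\label{eq:adapt}
P_WG_h\cong P_W\cO\quad\text{for small }W\ni x,
\end{equation}
and $P_W\cO\to\cO$ factors uniquely through $G_h$. Conversely, if $\ms G_h\subset W$, then $G_h\to\cO$ factors uniquely through $P_W\cO$. Take a decreasing sequence of adapted bumps with $\ms G_h$ shrinking to $x$. The two factorizations identify the pro-objects $\{G_h\}$ and $\{P_W\cO\}$.

The left adjoint of $\cO\otimes-$ is $\Gamma_c(Y;-)[m]$. It takes $G_h\to\cO$ to $I_\delta\to\mathbf 1$, because the sets $\{h>t\}$ with $0\le t<\delta$ are open balls. So the last term of \eqref{eq:stalk} is $\colim_\delta\Hom(A\otimes I_\delta,A')$. Both assertions now follow from \eqref{eq:I}.
\end{proof}

We call $F$ \emph{$\delta$-simple} if $\tau_\delta(F)=0$ and $\tau_c$ is the only non-zero element of $H^0\Hom(F,T_cF)$ for $0\le c<\delta$. By Lemma \ref{lem:end}, $G_h$ is $\delta$-simple.

\begin{lem}\label{lem:schur}
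Let $G,F,F'$ be $\delta$-simple and $4\eta<\delta$. If $G$ is an $\eta$-retract of $F\oplus F'$, then $G$ is $\eta$-equivalent to $F$ or to $F'$.
\end{lem}

\begin{proof}
We have $\tau_{2\eta}=vu+v'u'$, so we may assume $vu=\tau_{2\eta}$. Then $v(uv)u=\tau_{4\eta}\ne0$, which forces $uv=\tau_{2\eta}$.
\end{proof}

\begin{lem}\label{lem:bar}
Let $A\in\sT$ and $0<3\eta<\delta$. If $\tau_\delta(A)=0$ and $\tau_{\delta-\eta}(A)\ne0$, then a shift of $I_\delta$ is a $4\eta$-retract of $A$.
\end{lem}

\begin{proof}
Let $M$ be the persistence module of $A$. It is $\eta$-equivalent to $c\mapsto M(\eta\lfloor c/\eta\rfloor)$, which is given by a complex of graded $k[\tau_\eta]$-modules. Such a complex is the sum of its cohomology modules. These have bounded torsion, so they are direct sums of cyclic modules.

Applying the left adjoint in (T6), we see that $A$ is $\eta$-equivalent to a direct sum of shifts of objects $I_\ell$ with $\ell\le\delta+\eta$. The morphism $\tau_{\delta-3\eta}$ is non-zero on this sum, so some $\ell$ exceeds $\delta-3\eta$. For this $\ell$, the object $I_\ell$ is $3\eta$-equivalent to $I_\delta$.
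\end{proof}

\section{Quantization of a symplectic homeomorphism as an inductive limit.}\label{sec:quant}

\begin{defn}
Let $f:W\to f(W)$ be a homeomorphism between open subsets of cotangent bundles. A \emph{quantization} of $f$ is an equivalence $\Phi:\sT(W)\to\sT(f(W))$ that maps $\sT(W')$ onto $\sT(f(W'))$ for every open $W'\subset W$.
\end{defn}

\begin{thm}\label{thm:quant}
A symplectic homeomorphism has a quantization on a neighborhood of each point of its domain.
\end{thm}

We may work near $0\in V=T^*\R^n$. The next proposition turns a local $C^0$ estimate into a local estimate of the Hofer distance. It assumes nothing about $\varphi_H$ outside $D$.

\begin{prop}\label{prop:rigid}
Let $D\subset V$ be a ball centered at $0$. There are a neighborhood $W\Subset D$ of $0$ and constants $C,\epsilon_0>0$ with the following property. If $H$ has compact support and $|\varphi_H-\id|\le\epsilon$ on $D$, where $0<\epsilon\le\epsilon_0$, then $K_HP_W$ is $C\epsilon$-equivalent to a shift of $P_W$.
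\end{prop}

\begin{proof}
The constant $C$ may grow from line to line, but it does not depend on $H$ or $\epsilon$. Let $D'$ be the ball of half the radius. Fix a bump $h$ on $V$, adapted to $0$ and of height $\delta$, such that the kernel $G$ with symbol $G_h$ has $\ms G\subset D'\times D'$. Put $F=K_HG$. Both $G$ and $F$ are $\delta$-simple.

\smallskip\noindent{\bf Step 1}. Consider the diffeomorphism
$$
\rho(x_1,x_2,s)=(x_1\cos s-x_2\sin s,\ x_1\sin s+x_2\cos s,\ s)
$$
of $\R^n\times\R^n\times S^1$. Its cotangent lift rotates $(z_1,z_2)\in V\times V$. It changes $\sigma$, up to sign, by the rotation-invariant function $\mu(z_1,z_2)=x_1\cdot\xi_2-x_2\cdot\xi_1$, where $z_i=(x_i,\xi_i)$.

Let $\rho$ act on the target variables of a pair of kernels, and put
$$
E=\rho^{-1}(K_H\otimes\id)\,\rho\,(G\boxtimes G\boxtimes k_{S^1}).
$$
By (T2) and (T3), $K_H\otimes\id$ moves microsupports by $\varphi_H\times\id$. So at each point of $\ms E$ there are $w_1,w_2\in D$ with
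$$
|\sigma|=|\mu(\varphi_H(w_1),w_2)-\mu(w_1,w_2)|\le C\epsilon .
$$
Moreover $E_0=F\boxtimes G$ and $E_{-\pi/2}=G\boxtimes F$. By (T4), these two objects are $C\epsilon$-retracts of each other.

\smallskip\noindent{\bf Step 2}. In the second factor, take the stalk of the symbol at the center of $h$. This sends $G$ to $I_\delta$, and $F$ to an object $A\in\sT$ with $\tau_\delta(A)=0$. Hence $G\otimes A$ and
$$
F\otimes I_\delta\cong F\oplus T_\delta F[-1]
$$
are $C\epsilon$-retracts of each other. Since $F$ is $\delta$-simple, $\tau_{\delta-C\epsilon}(A)\ne0$. By Lemma \ref{lem:bar}, a shift of $I_\delta$ is a $C\epsilon$-retract of $A$.

As $G$ is a summand of $G\otimes I_\delta$, a shift of $G$ is then a $C\epsilon$-retract of $F\oplus T_\delta F[-1]$. By Lemma \ref{lem:schur}, $K_HG$ is $C\epsilon$-equivalent to a shift of $G$.

\smallskip\noindent{\bf Step 3}. By \eqref{eq:adapt} and (T2), there are neighborhoods $W\Subset W_1\Subset W_2\Subset D$ of $0$ with $P_{W_2}GP_{W_2}\cong P_{W_2}$. For $\epsilon_0$ small we have $W\subset\varphi_H^{-1}(W_1)\subset W_2$. Therefore
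$$
P_{W_1}K_HGP_W\cong K_HP_{\varphi_H^{-1}(W_1)}GP_W\cong K_HP_W,\qquad P_{W_1}GP_W\cong P_W .
$$
The proposition follows from Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
On a ball $D_1$ about $0$, the map $f$ is a uniform limit of symplectic embeddings. After shrinking $D_1$, these extend to compactly supported Hamiltonian diffeomorphisms $\varphi_j$ of $V$. By degree theory, every compact subset of $f(D_1)$ lies in $\varphi_j(D_1)$ for large $j$, and $\varphi_j^{-1}\to f^{-1}$ uniformly on it. Fix a smaller ball $D$, and pass to a subsequence with $|\varphi_j^{-1}\varphi_{j+1}-\id|\le2^{-j}\epsilon_0$ on $D$.

Let $K_j$ be the equivalence that (T3) assigns to $\varphi_j$. By Proposition \ref{prop:rigid}, we can replace the $K_j$ inductively by shifts so that $K_jP_W$ is a Cauchy sequence. Let $\Phi$ be its limit, given by (T7). Let $(u_j,v_j)$ be an $\eta_j$-equivalence between $K_jP_W$ and $\Phi$, with $\eta_j\to0$. Fix an open set $W'\subset W$.

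We first show that $\Phi$ maps $\sT(W')$ into $\sT(f(W'))$. If $F\in\sT(W'')$ with $W''\Subset W'$, then $K_jF\in\sT(f(W'))$ for large $j$. Hence the cone of $P_{f(W')}\Phi F\to\Phi F$ is at distance zero from $0$, and it vanishes by Lemma \ref{lem:cont} (1). Such objects $F$ generate $\sT(W')$.

Next, for a morphism $a:F\to T_cF'$ of any degree in $\sT(W)$, we have
$$
v_j\Phi(a)u_j=\tau_{2\eta_j}K_j(a),\qquad u_jK_j(a)v_j=\tau_{2\eta_j}\Phi(a).
$$
Since $K_j$ is an equivalence, $\tau_{4\eta_j}$ kills the kernel and cokernel of $a\mapsto\Phi(a)$. By Lemma \ref{lem:cont} (1), $\Phi$ is fully faithful on $\sT(W)$.

Thus $\Phi\sT(W')$ is a localizing subcategory of $\sT(f(W'))$. Let $E\in\sT(f(W'))$ be right orthogonal to it, and let $F\in\sT(W'')$ with $W''\Subset f(W')$. For large $j$ we have $K_j^{-1}F\in\sT(W')$, and $\Phi K_j^{-1}F$ is $\eta_j$-equivalent to $F$. Lemma \ref{lem:cont} (1) gives $\Hom(F,E)=0$. Hence $E=0$, and $\Phi\sT(W')=\sT(f(W'))$.
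\end{proof}

\section{Gluing at small energy.}\label{sec:glue}

Let $\dim X=2n$. The categories $\sT(W)$ form a presheaf on $X$, with restriction functors $P_W$. Let $\sS$ be its sheafification as a presheaf of large stable categories. Thus the stalk $\sS_x$ is the plain filtered colimit of the $\sT(W)$, with no completion. Objects, morphisms and equalities in $\sS$ are locally represented in the categories $\sT(W)$. The category $\sT$ acts on $\sS$.

We write $\sT_{\rm cpt}$ for the objects of $\sT(X)$ with compact $\ms$, and $\sS_{\rm cpt}$ for the compactly supported objects of $\sS(X)$. The image of $A\in\sT(X)$ in $\sS(X)$ is denoted by $\ul A$. Its support is $\ms A$. The complex $\Hom_\sS(\ul A,\ul B)$ consists of the global sections of the sheafification of $W\mapsto\Hom(P_WA,B)$. A morphism is a \emph{ghost} if its germ at every point is zero.

\begin{lem}\label{lem:ghost}
\begin{enumerate}
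\item A composite of $2n+1$ ghosts in $\sS_{\rm cpt}$ is zero.
\item For $c>0$, the morphism $\tau_c$ is zero on every object of $\sS_{\rm cpt}$.
\item A composite $A\to B$ of $2n+1$ ghosts in $\sT_{\rm cpt}$ factors through $\tau_\delta:A\to T_\delta A$ for some $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_{2n+1}$ be the ghosts, and let $K$ be the support of the source of $\alpha_1$. By dimension theory, $K$ is covered by open sets $W^1,\dots,W^{2n+1}$, each a finite disjoint union of arbitrarily small open sets. So we may assume that $\alpha_j$ vanishes on $W^j$.

In (1), $\alpha_j$ lifts to a section with support in $X\setminus W^j$. The composite then lifts to a section with support disjoint from $K$, so it is zero.

Small balls have small displacement energy. By Lemma \ref{lem:cont} (3), $\tau_{c/(2n+1)}$ is therefore a ghost, and (2) follows from (1).

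For (3), choose a smooth partition of unity $\chi_0,\dots,\chi_{2n+1}$ on $X$ such that $\chi_0$ vanishes near $K$ and $\chi_j$ has compact support in $W^j$ for $j\ge1$. Put $K_j=K_{\epsilon\chi_j}$. By (T3), $A\to K_0A$ is an isomorphism. For $j\ge1$ the fiber of $\id\to K_j$ takes values in $\sT(W^j)$, so $\alpha_j$ factors through $\id\to K_j$. By naturality, the composite factors through
$$
A\to K_{2n+1}\cdots K_1K_0A .
$$
For $\epsilon$ small, the Hamiltonian of the composed flow is at least $\epsilon/2$ everywhere. So this morphism factors through $\tau_{\epsilon/2}$.
\end{proof}

\begin{prop}\label{prop:hom}
For $A,B\in\sT_{\rm cpt}$ there is a natural fiber sequence
\begin{equation}\label{eq:hom}
\colim_{\delta\downarrow0}\Hom(T_\delta A,B)\to\Hom(A,B)\to\Hom_\sS(\ul A,\ul B).
\end{equation}
Thus the jump of $\Hom(A,T_\bullet B)$ at $c$ is $\Hom_\sS(\ul A,T_c\ul B)$.
\end{prop}

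\begin{proof}
Fix $B$, and let $\Psi(A)$ be the cone of $\Hom(A,B)\to\Hom_\sS(\ul A,\ul B)$. Let $y$ be a cohomology class of $\Psi(A)$.

A presheaf and its sheafification have the same stalks. So each point has a neighborhood $W$ such that $y$ dies in the cone of $\Hom(P_WA,B)\to\Hom_{\sS(W)}(\ul A,\ul B)$. For $W'\Subset W$ the object $P_{W'}A$ has support in $W$, so $y$ dies in $\Psi(P_{W'}A)$.

Cover $\ms A$ by finitely many such $W'$, and let $A_1$ be the cone of $\bigoplus P_{W'}A\to A$. Then $A\to A_1$ is a ghost in $\sT_{\rm cpt}$, and $y$ comes from $\Psi(A_1)$. Repeat this $2n+1$ times. By Lemma \ref{lem:ghost} (3), $y$ comes from $\Psi(T_\delta A)$ for small $\delta$, and so it dies in $\Psi(A\otimes I_\delta)$.

Now apply this to $A\otimes I_\delta$. Each class in $\Psi(A\otimes I_\delta)$ dies in $\Psi(A\otimes I_\delta\otimes I_\eta)$ for small $\eta$. The morphism $I_\eta\to I_\delta$ factors through $\pi:I_\delta\otimes I_\eta\to I_\delta$, since $\tau_\eta(I_\eta)=0$. Hence $\colim_\delta\Psi(A\otimes I_\delta)=0$. Using Lemma \ref{lem:ghost} (2), we get
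$$
\colim_\delta\Hom(A\otimes I_\delta,B)\cong\colim_\delta\Hom_\sS(\ul A\otimes I_\delta,\ul B)\cong\Hom_\sS(\ul A,\ul B).
$$
Together with \eqref{eq:I}, this gives \eqref{eq:hom}.
\end{proof}

\begin{prop}\label{prop:double}
Let $\cF\in\sS_{\rm cpt}$. For some $\delta>0$ there is $E\in\sT_{\rm cpt}$ with
$$
\ul E\cong\cF\oplus T_\delta\cF[-1],\qquad\tau_{2\delta}(E)=0 .
$$
\end{prop}

\begin{proof}
{\bf Step 1}. We show that $\cF$ is a retract of $\ul B$ for some $B\in\sT_{\rm cpt}$.

Suppose that a morphism $\ul B\to\cF$ is given, with cone $\cC$. On a small neighborhood $W$ of any point, $\cC$ is represented by some $C\in\sT(W)$, and $\cC\to\ul B[1]$ is represented by a morphism $C\to B[1]$ of $\sT(X)$. Let $W'\Subset W$. The morphism $P_{W'}C\to C$ extends by zero to $\ul{P_{W'}C}\to\cC$, and it is an isomorphism over $W'$.

Taking a finite sum, we obtain $Q\in\sT_{\rm cpt}$ and a morphism $\ul Q\to\cC$ that has a section near each point. Its composite with $\cC\to\ul B[1]$ comes from a morphism $Q\to B[1]$ of $\sT(X)$. Let $B'$ be the fiber of the latter. Then $\ul{B'}\cong\cF\times_\cC\ul Q$. So the cone $\cC'$ of $\ul{B'}\to\cF$ is the cone of $\ul Q\to\cC$, and $\cC\to\cC'$ is a ghost.

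Start with $B=0$ and repeat this $2n+1$ times. By Lemma \ref{lem:ghost} (1), $\cF$ maps to the last cone by zero. So the last morphism $\ul B\to\cF$ has a section.

\smallskip\noindent{\bf Step 2}. Let $p$ be the idempotent of $\ul B$ with image $\cF$. By \eqref{eq:hom}, the obstruction to lifting $p$ to $\sT(X)$ is divisible by $\tau_\delta$ for some $\delta>0$. It therefore vanishes after composition with $\pi:B\otimes I_\delta\to B$. So there is $u:B\otimes I_\delta\to B$ with $\ul u=p\,\ul\pi$.

Since $\tau_\delta(I_\delta)=0$, the morphism $\pi\otimes I_\delta$ has a section $s$. The endomorphism $q=(u\otimes I_\delta)s$ of $B\otimes I_\delta$ satisfies $\ul q=p\otimes I_\delta$. Put
$$
E=\colim\big(B\otimes I_\delta\xrightarrow{q}B\otimes I_\delta\xrightarrow{q}\cdots\big).
$$
This is the cone of a map between two objects killed by $\tau_\delta$, so $\tau_{2\delta}(E)=0$.

For small $W$, the morphism $P_Wq$ is the projection onto a summand representing $\cF\otimes I_\delta$, and $P_W$ preserves colimits. Hence $\cF\otimes I_\delta\to\ul B\otimes I_\delta\to\ul E$ is an isomorphism near each point, and so it is an isomorphism. Finally, $\cF\otimes I_\delta\cong\cF\oplus T_\delta\cF[-1]$ by Lemma \ref{lem:ghost} (2).
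\end{proof}

\section{Local uniqueness and the Liouville class.}\label{sec:unique}

\begin{defn}
Let $x$ be a point of a $C^0$-Lagrangian $L$. A \emph{brane} at $x$ is an object $\cF\in\sS_x$ supported in $L$ such that $\Hom(\cF,T_c\cF)$ is $k$ for $c=0$ and zero for $c\ne0$.
\end{defn}

Distinct shifts of a brane are not isomorphic. Since $k=\mathbb F_2$, the space of automorphisms of a brane is contractible.

\begin{prop}\label{prop:brane}
Branes at $x$ exist, and any two are shifts of each other.
\end{prop}

\begin{proof}
By Theorem \ref{thm:quant}, we may assume that $L$ is the zero section of $T^*Y$. Then $\cO$ is a brane by Lemma \ref{lem:stalk}. Let $\cF$ be another one. Represent it by an object $F$ whose $\ms$ meets a box $U\times\{|\xi|<r\}$ around $x$ only in the zero section.

\smallskip\noindent{\bf Step 1}. We show that $\cF$ is a retract of the germ of $\cO\otimes A$ for some $A\in\sT$.

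Choose smooth functions $0\le g_0\le g$, compactly supported in $U$, with $|dg_0|,|dg|<r/2$. We require that $g$ is constant near $x$ and that $dg_0(x)\ne0$. Let $\chi(\xi)\ge0$ be a cutoff with compact support in $\{|\xi|<r\}$, equal to $1$ for $|\xi|\le r/2$. Let $F'$ be the fiber of $F\to K_{g\chi}F$.

By (T1) and (T3), $\ms F'$ lies in the box, and there it lies in the zero section together with the graph of $\pm dg$. By (T4), $F'\cong\cO\otimes A$ over a ball around $x$. The morphism $F\to K_{g\chi}F$ factors through $K_{g_0\chi}F$, whose germ at $x$ is zero. So $F'\to F$ has a section in $\sS_x$.

\smallskip\noindent{\bf Step 2}. Repeat Step 2 of the proof of Proposition \ref{prop:double}, with the functor $\cO\otimes-:\sT\to\sS_x$ and with \eqref{eq:stalk} in place of \eqref{eq:hom}. We get $\delta>0$ and $A'\in\sT$ with $\tau_{2\delta}(A')=0$ and
\begin{equation}\label{eq:A}
\cO\otimes A'\cong\cF\oplus T_\delta\cF[-1]\quad\text{in }\sS_x .
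\end{equation}
By \eqref{eq:stalk}, the module $M(c)=\Hom(A',T_cA')$ jumps only at $0$ and $\pm\delta$, and its jump at $\delta$ is $k[1]$. On $[\delta,\infty)$ it is constant by Lemma \ref{lem:cont} (2), and it is killed by $\tau_{2\delta}$, so it is zero. Hence it is constantly $k$ on $[0,\delta)$. This shows that $A'$ is $\delta$-simple.

By Lemmas \ref{lem:bar} and \ref{lem:schur}, for every $\eta>0$ the object $A'$ is $\eta$-equivalent to a shift of $I_\delta$. If $T_cI_\delta[d]$ is $\eta$-equivalent to $I_\delta$ and $2\eta<\delta$, then Lemma \ref{lem:end} gives $d=0$ and $|c|\le\eta$. So these shifts converge as $\eta\to0$, and $A'$ is a shift of $I_\delta$ by (T7).

By \eqref{eq:A}, $\cF$ is now a retract of the sum of two shifts of $\cO$. All three objects have endomorphism ring $k$, so $\cF$ is isomorphic to one of the two.
\end{proof}

A representative of a brane at $x$ is a brane at all nearby points of $L$, since this holds for $\cO$. The branes therefore form a principal $\Z\times\R$-covering $\mathfrak B\to L$, where $\R$ has the discrete topology.

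\begin{defn}\label{def:liou}
The class $\lambda_L\in H^1(L;\R)$ is the class of the principal $\R$-covering $\mathfrak B/\Z$.
\end{defn}

\begin{cor}\label{cor:transport}
Let $f:U\to f(U)$ be a symplectic homeomorphism between open subsets of cotangent bundles. The germs of quantizations of $f$ form a principal $\Z\times\R$-covering of $U$. If $U$ is simply connected, there is an equivalence $\sS|_U\cong\sS|_{f(U)}$ over $f$ that is compatible with the action of $\sT$.
\end{cor}

\begin{proof}
Germs exist by Theorem \ref{thm:quant}. Two of them differ by a quantization $\Theta$ of the identity on some $W\ni x$. We have $P_{W_2}\Theta P_{W_1}=0$ for disjoint $W_1,W_2\subset W$. So near $(x,x)$ the kernel of $\Theta$ is supported in the diagonal. Also
$$
\Hom(\Theta P_{W'},T_c\Theta P_{W'})=\Hom(P_{W'},T_cP_{W'})
$$
for $W'\subset W$. By (T5) and Lemma \ref{lem:stalk}, the kernels of $\id$ and $\Theta$ are thus branes on the diagonal. By Proposition \ref{prop:brane}, the germ of $\Theta$ is a unique shift of $\id$, and its space of automorphisms is contractible.

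Hence the sheafification of the presheaf of spaces of quantizations has discrete stalks, and it is a principal covering. Quantizations commute with the projectors, so this sheaf maps to the sheaf of $\sT$-linear equivalences of $\sS$ over $f$. It has a section if $U$ is simply connected.
\end{proof}

\begin{lem}\label{lem:smooth}
If $f$ is smooth, the germs of its quantizations modulo $\Z$ correspond bijectively to the germs of its lifts to $X\times\R$ that preserve the contact form. This correspondence respects composition. If $L$ is smooth, $\mathfrak B/\Z$ is the covering by germs of Legendrian lifts of $L$.
\end{lem}

\begin{proof}
Locally $f=\varphi_H$. By Corollary \ref{cor:transport}, every germ of a quantization is a shift of $K_H$, so it moves microsupports by a lift of $f$. The functor $T_c$ translates this lift by $c$. This proves the first two assertions. For the last, use smooth charts and note that the microsupport of $\cO$ is a Legendrian lift of the zero section.
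\end{proof}

Legendrian lifts of a smooth $L$ correspond to primitives of the Liouville form on $L$. So, with the appropriate sign convention in Definition \ref{def:liou}, $\lambda_L$ is the Liouville class.

\section{From small energy to large energy.}\label{sec:grow}

\begin{prop}\label{prop:grow}
Let $\cF\in\sS_{\rm cpt}$ be non-zero and $a\in(0,\infty]$. Put $J_c=\Hom_\sS(\cF,T_c\cF)$, and assume the following.
\begin{enumerate}
\item $J_c=0$ for all but finitely many $c$.
\item $J_c=0$ for $0<c<a$.
\item For $c<0$, the cohomology of $J_c$ lies in degrees $\ge4$.
\end{enumerate}
Then $e(\supp\cF)\ge a$.
\end{prop}

\begin{proof}
Let $E_\delta$ be the object given by Proposition \ref{prop:double}. By induction we construct, for $\ell=\delta,2\delta,\dots$, objects $E_\ell\in\sT_{\rm cpt}$ with
$$
\ul{E_\ell}\cong\cF\oplus T_\ell\cF[-1].
$$
Given $E_\ell$, put $M(c)=\Hom(T_\ell E_\delta[-1],T_cE_\ell)$. By Proposition \ref{prop:hom}, its jump at $c$ is
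$$
J_c\oplus J_{c-\delta}[1]\oplus J_{c-\ell}[1]\oplus J_{c-\ell-\delta}[2].
$$
Only finitely many jumps are non-zero. For $c\ll0$ the module $M$ is constant and is killed by $\tau_{2\delta}$, so it is zero. The jumps at negative $c$ lie in degrees $\ge2$. Hence $H^1M(0-)=0$, and every morphism of degree zero
$$
T_\ell\cF[-1]\oplus T_{\ell+\delta}\cF[-2]\longrightarrow\cF\oplus T_\ell\cF[-1]
$$
lifts to a morphism $T_\ell E_\delta[-1]\to E_\ell$. Lift the one that is the identity on $T_\ell\cF[-1]$ and has no other component. Its cone is the required $E_{\ell+\delta}$.

Now let $0<b<a$. The jump of $\Hom(E_\ell,T_\bullet E_\ell)$ at $c$ is
$$
J_c\oplus J_c\oplus J_{c+\ell}[-1]\oplus J_{c-\ell}[1].
$$
For large $\ell$ this vanishes for all $c\in(0,b)$. By Lemma \ref{lem:cont} (2), the identity of $E_\ell\ne0$ survives, that is, $\tau_c(E_\ell)\ne0$ for $c<b$. Since $\ms E_\ell=\supp\cF$, Lemma \ref{lem:cont} (3) gives $e(\supp\cF)\ge b$.
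\end{proof}

\section{The proof of Theorems \ref{thm:lag} and \ref{thm:squeeze}.}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
Let $\mathfrak B_0$ be a component of $\mathfrak B$. It is a principal covering of $L$ for a subgroup $\Gamma\subset\Z\times\R$. Put
$$
A_\Gamma=\bigoplus_{(d,c)\in\Gamma}T_c\mathbf 1[d]\in\sT .
$$
The shifts of $\mathbf 1$ have contractible spaces of automorphisms, so $\Gamma$ acts coherently on $\sT$ and on $\sS$. The object $A_\Gamma$ is induced from the trivial subgroup, so it is a homotopy fixed point of this action.

The objects of $\sS$ supported in $L$ form a sheaf on $L$. Tensoring a brane with $A_\Gamma$ defines a $\Gamma$-invariant map from $\mathfrak B_0$ to this sheaf, which descends to $\mathfrak B_0/\Gamma=L$. We obtain $\cF\in\sS_{\rm cpt}$ with support $L$. In a chart near any point of $L$, it corresponds to a shift of $\cO\otimes A_\Gamma$.

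Proposition \ref{prop:double} gives $E\ne0$ with $\ms E=L$. By Lemma \ref{lem:cont} (1), $\tau_c(E)\ne0$ for some $c>0$. By Lemma \ref{lem:cont} (3), $e(L)\ge c$. This proves (1).

If $\lambda_L=0$, then $\Gamma\subset\Z$, so $A_\Gamma=\mathbf 1\otimes A_0$ for a complex of vector spaces $A_0$. By Lemma \ref{lem:stalk}, the sheaf of morphisms from $\cF$ to $T_c\cF$ has zero stalks for $c\ne0$. Thus $J_c=0$ for $c\ne0$, and Proposition \ref{prop:grow} applies with $a=\infty$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squeeze}]
For $n=1$ the embedding preserves area, so assume $n\ge2$. Let $f$ be the embedding and put $V=\R^{2n}=\mathbb C^n$. For a suitable sign of $\sqrt{-1}$, the map
$$
\Xi(y,\xi)=\big(y+\sqrt{-1}\,\xi/2,\ y-\sqrt{-1}\,\xi/2\big)
$$
is a linear symplectomorphism $T^*V\to V\times V^-$. The set $U=\Xi^{-1}(B^{2n}(r)\times V)$ is convex, and $g=(f\times\id)\circ\Xi$ is a topological symplectic embedding of $U$ into $B^2(R)\times\R^{4n-2}$.

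Let $0<a<\pi r^2$. Since
$$
\int_0^r2\sqrt{r^2-\varrho^2}\,d\varrho=\pi r^2/2,
$$
there is a bump $h$ on $V$, centered at $0$ and of height $a/2$, with $|y|^2+|\nabla h(y)|^2/4<r^2$ on $\supp h$. Put $G=k_{\{-h\le t<h\}}$. The set $\ms G$ consists of points $(y,\pm\nabla h(y))$ with $y\in\supp h$. The vector $\sqrt{-1}\,\nabla h(y)$ is orthogonal to $y$, so $\ms G\subset U$.

The object $G$ is the tensor product of $G_{2h}$ with the invertible object $k_{\{t\ge-h\}}$. By Lemma \ref{lem:end} and Proposition \ref{prop:hom}, the complex $\Hom_\sS(\ul G,T_c\ul G)$ vanishes unless $c\in\{0,\pm a\}$. For $c=-a$ it lies in degree $2n+1\ge5$.

Transport $\ul G$ along $g$ by Corollary \ref{cor:transport}, and extend it by zero. The result satisfies the hypotheses of Proposition \ref{prop:grow}, so $e(g(\ms G))\ge a$. A compact subset of $B^2(R)\times\R^{4n-2}$ has displacement energy at most $\pi R^2$. Hence $a\le\pi R^2$ for every $a<\pi r^2$, and $r\le R$.
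\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
Put $M=(\R^{2n},d\theta)$, and let $L\subset M$ be a closed connected exact Lagrangian submanifold. Suppose that $f$ is a topological symplectic embedding of $M$ into the standard $\R^{2n}$.

Consider germs of triples consisting of a Darboux chart $\psi$ of $M$, a lift of $\psi$ carrying $dt+\theta$ to the standard contact form, and a quantization of $f\psi^{-1}$ modulo $\Z$. By Lemma \ref{lem:smooth}, a change of lifted chart determines a quantization modulo $\Z$, and we use it to identify triples. By Corollary \ref{cor:transport}, the equivalence classes form a principal $\R$-covering of $M$. It has a section because $M$ is contractible.

Choose a Legendrian lift of $L$. In each lifted chart it determines branes modulo $\Z$, by Lemma \ref{lem:smooth}. The section carries them to a global section of $\mathfrak B/\Z$ over the $C^0$-Lagrangian $f(L)$. So $\lambda_{f(L)}=0$, which contradicts Corollary \ref{cor:lag}.
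\end{proof}

\section{A concluding remark: what remains open.}

The smooth approximations were used only to prove Theorem \ref{thm:quant}. Everything afterwards depends only on the existence of local quantizations. In particular, we have not shown that a symplectic homeomorphism or a $C^0$-Lagrangian has a global smooth approximation.

For smooth Lagrangians, the gluing construction leads further, to the theorem that a closed connected exact Lagrangian in $T^*N$, with $N$ closed and connected, is homotopy equivalent to $N$; see \cite{Gu}. We do not prove this for $C^0$-Lagrangians. The objects $E_\ell$ of Section \ref{sec:grow} are a natural starting point, but their microsupports need not be bounded in the variable $t$, so the smooth argument does not apply as it stands.

\end{document}
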